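\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\underline{\delta}}
\newcommand{\du}{\overline{\delta}}

\title{Universality of resonances for semialgebraic Anosov maps on tori}
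\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The resonances of analytic Anosov diffeomorphisms are shown to be programmable. To a finite automaton acting on a lattice by integer matrices we associate a symplectic Anosov diffeomorphism of a torus, analytic and with semialgebraic graph, whose non-trivial resonances are exactly the non-zero eigenvalues of a weighted adjacency matrix of the automaton. It follows that no algorithm decides whether such a map has a non-trivial resonance, or equivalently whether it mixes super-exponentially. It also follows that the resonances can decay like $\exp(-n^{1/\alpha+o(1)})$ for any computable real $\alpha\geq1$, and that they need not have a decay exponent at all. We determine all pairs of lower and upper exponents in $[1,\infty)$ that occur for semialgebraic Anosov diffeomorphisms of tori.
\end{abstract}

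\tableofcontents

\section{Introduction}

Let $F$ be a smooth Anosov diffeomorphism of a closed manifold of dimension $d$, and let $C_F\colon f\mapsto f\circ F$ be its composition operator. The series $\sum_{j\geq0}z^{-j-1}C_F^j$, viewed as a family of operators from smooth functions to distributions, continues meromorphically to $\C\setminus\{0\}$ \cite{GL}. Its poles are the \emph{Pollicott--Ruelle resonances} of $F$, and they give the exponential rates that appear in correlation functions. By \cite{Ki,LT,BT}, the \emph{dynamical determinant}
\begin{equation}\label{eq:det}
d_F(z)=\exp\Big(-\sum_{j\geq1}\frac{z^j}{j}\sum_{F^j(\theta)=\theta}\frac{1}{|\det(\Id-DF^j(\theta))|}\Big)
\end{equation}
extends to an entire function whose zeros are the reciprocals of the resonances, with multiplicities. The number $1$ is always a resonance, and the others are called \emph{non-trivial}. We write $N_F(r)$ for the number of resonances of modulus at least $r$, and define the \emph{lower} and \emph{upper exponents}
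\[
\dl(F)=\liminf_{r\to0}\frac{\log N_F(r)}{\log|\log r|},\qquad
\du(F)=\limsup_{r\to0}\frac{\log N_F(r)}{\log|\log r|}.
\]
If both equal $\alpha>0$, then the resonances, ordered by decreasing modulus, satisfy $|\lambda_n|=\exp(-n^{1/\alpha+o(1)})$.

For real-analytic $F$, J\'ez\'equel \cite{J}, extending work of Rugh \cite{Ru} and Faure and Roy \cite{FR}, proved that
\begin{equation}\label{eq:jez}
|d_F(z)|\leq C\exp\big(C(\log(1+|z|))^{d+1}\big)\quad\text{and}\quad N_F(r)=O(|\log r|^d),
\end{equation}
so that $\du(F)\leq d$. Lower bounds are harder to come by. Linear Anosov maps have no non-trivial resonances, and Adam \cite{A} showed that generic small perturbations of them on $\T^2$ have at least one. Explicit infinite spectra were found in \cite{SBJ1,PoS}. Slipantschuk, Bandtlow and Just \cite{SBJ2} then treated a large class of rational Anosov maps of $\T^2$. They expressed every resonance through the multipliers of finitely many complex fixed points, and found that the exponent exists and is $0$, $1$ or $2$. Their examples were used in \cite{J} to show that $\du=2$ on a dense set of analytic Anosov diffeomorphisms of $\T^2$. For recent work on mixing rates of Blaschke deformations see \cite{Sh}.

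As far as we know, every exponent determined so far for an analytic Anosov diffeomorphism is an integer. This raises two questions. Which decay rates can occur? And, in the higher-dimensional theory anticipated in \cite{SBJ2}, can the resonances of an explicitly given map always be described? We answer the first question for semialgebraic maps and exponents at least $1$, and show that the answer to the second is negative in a strong sense.

Both answers come from a new class of exactly solvable maps. As in \cite{SBJ1,PoS}, the composition operator is triangular with respect to Fourier modes. We order the modes by an indefinite quadratic form, in the spirit of the hyperbolicity criteria of Lewowicz \cite{Le} and Wojtkowski \cite{W}, which makes the triangular structure stable under composition in every dimension. For compositions of Blaschke shears and linear maps, the diagonal part sends each mode to at most one mode. The main new ingredient is an area-preserving map of $\T^2$ whose diagonal part sends a mode to \emph{two} modes. Together with linear maps, this single branching is enough to carry out arbitrary computations on the lattice of modes.

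\subsection{Statement of results}

We regard $\T^d=\{\theta\in\C^d:|\theta_i|=1\}$ as a subset of $\R^{2d}$. A diffeomorphism of $\T^d$ is called \emph{semialgebraic} if it is real-analytic and its graph is defined by finitely many polynomial equations and inequalities with rational coefficients. By quantifier elimination \cite{Ta} these maps form a group, and formulas for products and inverses can be computed. We write $|y|$ for the $\ell^1$ norm of a vector $y$.

A \emph{linear automaton} of rank $n$ is a finite directed graph with vertex set $S$ and at least one edge, loops and multiple edges being allowed. Each edge $e$ carries a matrix $M_e\in\GL_n(\Z)$ with $M_e\equiv\Id\pmod2$ and a linear subspace $V_e\subseteq\Q^n$, its \emph{guard}. The \emph{configurations} are the elements of $X=S\times(\Z^n\setminus\{0\})$. We write $(s,y)\to(s',y')$ if there is an edge $e$ from $s$ to $s'$ with $y\in V_e$ and $y'=M_ey$.

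\begin{theorem}\label{thm:A}
For every linear automaton there are a symplectic semialgebraic Anosov diffeomorphism $F$ of a torus, a matrix $T$ indexed by $X\times X$ and constants $c,C>0$ with the following properties.
\begin{enumerate}[(i)]
\item If $(s,y)\to(s',y')$, then $e^{-C|y|}\leq T((s,y),(s',y'))\leq e^{-c|y|}$. All other entries of $T$ vanish.
\item The matrix $T$ is trace-class on $\ell^2(X)$, and $d_F(z)=(1-z)\det(\Id-zT)$.
\end{enumerate}
The map $F$ is computed from the automaton by an algorithm, and the dimension of the torus depends only on the rank and on the numbers of vertices and edges.
\end{theorem}

We say that a volume-preserving map $F$ \emph{mixes super-exponentially} if $\int(f\circ F^j)g\,dm-\int f\,dm\int g\,dm=O(\eta^j)$ for all smooth $f,g$ and all $\eta>0$, where $m$ is the normalised volume.

\begin{theorem}\label{thm:B}
There are an integer $d$ and an algorithm which assigns to each Turing machine a symplectic semialgebraic Anosov diffeomorphism $F$ of $\T^d$ such that the following holds.
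\begin{enumerate}[(i)]
\item If the machine does not halt, then $F$ has no non-trivial resonance and mixes super-exponentially.
\item If the machine halts, then $F$ has infinitely many resonances and does not mix super-exponentially.
\end{enumerate}
In particular, both the existence of a non-trivial resonance and super-exponential mixing are undecidable for semialgebraic Anosov diffeomorphisms of $\T^d$.
\end{theorem}

Our last result takes the place of the trichotomy of \cite{SBJ2} in higher dimensions. A sequence of rationals is \emph{computable} if some algorithm prints its terms one after another.

\begin{theorem}\label{thm:C}
For real numbers $1\leq\alpha\leq\beta$ the following are equivalent.
\begin{enumerate}[(i)]
\item There is a semialgebraic Anosov diffeomorphism $F$ of a torus with $\dl(F)=\alpha$ and $\du(F)=\beta$.
\item There is a computable sequence of rationals with limit inferior $\alpha$ and limit superior $\beta$.
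\end{enumerate}
When (ii) holds, $F$ can be chosen symplectic, on a torus whose dimension depends only on $\lceil\beta\rceil$.
\end{theorem}

Thus there are analytic Anosov diffeomorphisms with $|\lambda_n|=\exp(-n^{2/3+o(1)})$, or with $|\lambda_n|=\exp(-n^{1/\pi+o(1)})$. Others have a non-computable exponent, and others have $\dl=1$ and $\du=2$, so that they obey no Weyl law even on a logarithmic scale.

\begin{rem}
Theorem \ref{thm:C} is modelled on the characterisations of entropies and growth-type invariants of multidimensional subshifts by Hochman and Meyerovitch \cite{HM} and Meyerovitch \cite{Me}. Undecidability is known for orbits of smooth systems \cite{Mo} and for spectral gaps of quantum spin systems \cite{CPW}, and \cite{CMS} contains impossibility results for learning $L^2$ spectra of composition operators from data. On the other hand, Cotler and Rezchikov \cite{CR} show that Axiom~A systems cannot robustly simulate universal Turing machines. There is no conflict with Theorem \ref{thm:B}: our computation is carried out on Fourier modes rather than on points, and relies on the exact vanishing of matrix entries.
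\end{rem}

\begin{rem}
The dimensions we obtain are large, and we have not tried to reduce them. The construction uses the inverse of a rational map, and we do not know whether the theorems hold for rational maps, or on $\T^2$. We also do not know whether exponents strictly between $0$ and $1$ occur. Our maps are very special, so the results have no bearing on the generic behaviour conjectured in \cite{SBJ2}.
\end{rem}

Section \ref{sec:monotone} begins with an elementary example and then computes the dynamical determinant of a monotone map. In Section \ref{sec:programs} we introduce the branching map and prove Theorem \ref{thm:A}. In Section \ref{sec:counter} we find all resonances of the maps associated to counter automata and deduce Theorem \ref{thm:B}. Section \ref{sec:rates} contains the proof of Theorem \ref{thm:C}. Two elementary programming lemmas are proved in Appendix \ref{sec:aux}.

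\section{Monotone diffeomorphisms of the torus}\label{sec:monotone}

\subsection{An elementary example}

\begin{notation}
Points of $\T^{2n}$ are written $(\zeta,\omega)\in\T^n\times\T^n$. Derivatives are taken in angular coordinates, and the symplectic form is $\sum_i d\arg\zeta_i\wedge d\arg\omega_i$. For $k=(x,\xi)\in\R^n\times\R^n$ we set
\[
Q(k)=x\cdot\xi,
\]
and for integer $k$ we set $\chi_k(\zeta,\omega)=\zeta^x\omega^\xi$. For a volume-preserving diffeomorphism $G$ we write
\[
G[k,k']=\int(\chi_k\circ G)\,\overline{\chi_{k'}}\,dm .
\]
This matrix is unitary, so its entries have modulus at most $1$, and
\begin{equation}\label{eq:product}
(G_1\circ G_2)[k,k']=\sum_{l\in\Z^{2n}}G_1[k,l]\,G_2[l,k'],
\end{equation}
with absolute convergence by the Cauchy--Schwarz inequality.
\end{notation}

Throughout the paper we fix
\[
a=\tfrac16,\qquad b(\zeta)=\frac{\zeta+a}{1+a\zeta}.
\]
The angular derivative of $b$ on $\T$ is $|b'|$, and $5/7\leq|b'|\leq7/5$. For $u,v\in\Z$ put
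\[
I_0(u,v)=\int_\T\zeta^ub(\zeta)^v\,dm,\qquad I_1(u,v)=\int_\T\zeta^ub(\zeta)^v\,|b'(\zeta)|\,dm .
\]

\begin{lem}\label{lem:I}
If $uv\geq0$, then $I_0(u,v)=0^{|u|}a^{|v|}$ and $I_1(u,v)=(-a)^{|u|}0^{|v|}$, where $0^0=1$. In particular both vanish if $uv>0$.
\end{lem}

\begin{proof}
The measures $dm$ and $|b'|\,dm$ are the harmonic measures of the unit disk at $0$ and at $-a$. For $u,v\geq0$ the function $\zeta^ub(\zeta)^v$ is holomorphic on the closed disk, and we evaluate it at these points. The case $u,v\leq0$ follows by complex conjugation.
\end{proof}

\begin{example}\label{ex:shear}
Consider the shear $B(\zeta,\omega)=(\zeta\,b(\omega),\omega)$ of $\T^2$. For $k=(x,\xi)$ and $k'=(x',\xi')$ we have $B[k,k']=\one_{x'=x}\,I_0(\xi-\xi',x)$. By Lemma \ref{lem:I} this vanishes unless $Q(k')-Q(k)=x(\xi'-\xi)\geq0$. The only non-zero entries with $Q(k')=Q(k)$ are $B[k,k]=a^{|x|}$. The derivative increases $Q$ as well, since $DB^{\mathsf T}k=(x,\xi+|b'(\omega)|x)$ and so
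\begin{equation}\label{eq:Bgain}
Q(DB^{\mathsf T}k)-Q(k)=|b'(\omega)|\,x^2\geq\tfrac57x^2 .
\end{equation}
Now compose $B$ with the same shear in the other variable. The matrix of the composition is triangular when the modes are ordered by $Q$, with diagonal entries $a^{|x|+|\xi|}$. By Proposition \ref{prop:det} below, these numbers are its resonances. This is a spectrum of the kind found in \cite{SBJ1,PoS,SBJ2}.
\end{example}

\subsection{Determinants of monotone maps}

\begin{defn}
A smooth symplectic diffeomorphism $G$ of $\T^{2n}$ is \emph{monotone} if
\begin{enumerate}[(M1)]
\item $G[k,k']=0$ whenever $Q(k')<Q(k)$, and
\item $Q(DG(\theta)^{\mathsf T}k)\geq Q(k)$ for all $\theta\in\T^{2n}$ and $k\in\R^{2n}$.
\end{enumerate}
It is \emph{strictly monotone} if, in addition, the difference in (M2) is at least $c|k|^2$ for some $c>0$. The \emph{diagonal part} of $G$ is the matrix
\[
G^0[k,k']=\one_{Q(k')=Q(k)}\,G[k,k'].
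\]
\end{defn}

\begin{lem}\label{lem:compose}
If $G_1$ and $G_2$ are monotone, then so is $G_1\circ G_2$, and $(G_1\circ G_2)^0=G_1^0G_2^0$. If $G_1$ is strictly monotone, then so is $G_1\circ G_2$.
\end{lem}

\begin{proof}
Only terms with $Q(k)\leq Q(l)\leq Q(k')$ contribute to \eqref{eq:product}. This gives (M1) and the formula for the diagonal part. The remaining claims follow from $D(G_1\circ G_2)^{\mathsf T}k=DG_2^{\mathsf T}(DG_1^{\mathsf T}k)$.
\end{proof}

For monotone maps the determinant can be found without constructing an anisotropic space. The trace computation below is of the same kind as the trace formula in \cite{FR}.

\begin{prop}\label{prop:det}
Let $F$ be strictly monotone with $\sum_{k,k'}|F^0[k,k']|<\infty$. Then $F$ is Anosov, $F^0$ is trace-class on $\ell^2(\Z^{2n})$, and $d_F(z)=\det(\Id-zF^0)$.
\end{prop}

\begin{proof}
Let $\Omega(x,\xi)=(\xi,-x)$, so that $Q\circ\Omega=-Q$. The matrix $A=DF(\theta)$ satisfies $A^{\mathsf T}\Omega A=\Omega$. Applying strict monotonicity to $k=\Omega Av$ gives
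\[
Q(Av)-Q(v)\geq c|Av|^2\qquad(v\in\R^{2n}).
\]
A diffeomorphism whose derivative strictly increases a continuous non-degenerate quadratic form on non-zero vectors is Anosov \cite{Le}. The same inequality shows that $DF^j(\theta)-\Id$ is invertible for every $\theta\in\T^{2n}$ and $j\geq1$.

Hence $\Phi(\theta)=F^j(\theta)\,\theta^{-1}$, with products taken in the group $\T^{2n}$, is a finite covering of the torus. The measure $\Phi_*m$ has the smooth density
\[
\varphi(\theta')=\sum_{\Phi(\theta)=\theta'}|\det(\Id-DF^j(\theta))|^{-1},
\]
and $F^j[k,k]=\int\chi_k\circ\Phi\,dm=\int\chi_k\varphi\,dm$. Summing the Fourier series of $\varphi$ at the identity element and using Lemma \ref{lem:compose}, we obtain
\[
\sum_{F^j(\theta)=\theta}\frac1{|\det(\Id-DF^j(\theta))|}=\sum_kF^j[k,k]=\sum_k(F^0)^j[k,k].
\]
A matrix with summable entries is trace-class, so the last sum is $\Tr((F^0)^j)$. By \eqref{eq:det}, $d_F(z)=\det(\Id-zF^0)$ for small $z$, and hence for all $z$.
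\end{proof}

\section{Composition operators that run programs}\label{sec:programs}

\subsection{A map with two branches}

Define rational maps of $\T^2$ by
\[
P_+(\zeta,\omega)=\big(\zeta^2b(\omega),\;b(\zeta)\,\omega\big),\qquad
P_-(\zeta,\omega)=\big(\zeta^{-2}b(\omega),\;b(\zeta)\,\omega^{-1}\big).
\]
The first is a two-dimensional Blaschke product in the sense of Pujals and Shub \cite{PuS}. The derivatives
\[
DP_\pm=\begin{pmatrix}\pm2&|b'(\omega)|\\|b'(\zeta)|&\pm1\end{pmatrix}
\]
have the same determinant $J=2-|b'(\zeta)||b'(\omega)|\geq2-\frac{49}{25}>0$, and $\int J\,dm=1$. Both maps are therefore coverings of degree one, that is, diffeomorphisms. It follows that
\[
H=P_+\circ P_-^{-1}
\]
is a symplectic semialgebraic diffeomorphism of $\T^2$.

\begin{lem}\label{lem:H}
The map $H$ is strictly monotone, and for $k=(x,\xi)$ we have
\[
H^0[k,k']=2a^{2|x|+2|\xi|}\,\one_{k'=-k}-a^{4|x|+2|\xi|}\,\one_{k'=k}.
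\]
\end{lem}

\begin{proof}
Let $k'=(x',\xi')$. We shall use the identity
\begin{equation}\label{eq:polar}
2\big(Q(k')-Q(k)\big)=(x+x')(\xi'-\xi)+(\xi+\xi')(x'-x).
\end{equation}
Changing variables by $P_-$ gives $H[k,k']=\int(\chi_k\circ P_+)\overline{(\chi_{k'}\circ P_-)}\,J\,dm$, where
\[
(\chi_k\circ P_+)\,\overline{(\chi_{k'}\circ P_-)}=\zeta^{2(x+x')}b(\zeta)^{\xi-\xi'}\cdot\omega^{\xi+\xi'}b(\omega)^{x-x'}.
\]
With $\sigma_1=(2(x+x'),\xi-\xi')$ and $\sigma_2=(\xi+\xi',x-x')$ we obtain
\[
H[k,k']=2I_0(\sigma_1)I_0(\sigma_2)-I_1(\sigma_1)I_1(\sigma_2).
\]
By Lemma \ref{lem:I}, this vanishes unless both summands on the right of \eqref{eq:polar} are non-negative, which proves (M1). If moreover $Q(k')=Q(k)$, then both summands are zero, and Lemma \ref{lem:I} evaluates all four integrals. The first product is then non-zero only for $k'=-k$, and the second only for $k'=k$, with the stated values.

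For real $k$, the relation $k'=DH^{\mathsf T}k$ means $DP_-^{\mathsf T}k'=DP_+^{\mathsf T}k$, that is,
\[
2(x+x')=|b'(\zeta)|(\xi'-\xi),\qquad \xi+\xi'=|b'(\omega)|(x'-x).
\]
So \eqref{eq:polar} equals $\frac12|b'(\zeta)|(\xi'-\xi)^2+|b'(\omega)|(x'-x)^2\geq0$. It vanishes only if $k'=k$, and then $k=0$ by the same two equations. Strict monotonicity follows by compactness.
\end{proof}

\begin{rem}
By Proposition \ref{prop:det}, $H$ is itself an Anosov map. Its non-trivial resonances are $-a^{4|x|+2|\xi|}\pm2a^{2|x|+2|\xi|}$, one pair for each pair $\pm k\neq0$. The first trace can be checked by hand. The fixed points of $H$ correspond to the eight solutions of $\zeta^4=\omega^2=1$, and each contributes $J/8$. The total is $2-\frac{1+a^4}{1-a^4}\cdot\frac{1+a^2}{1-a^2}$, which is indeed $\sum_kH^0[k,k]$.
\end{rem}

\subsection{Programs}

We shall store data in the modes with $\xi=0$. The \emph{reduced matrix} of a monotone map $G$ is
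\[
\overline G(x,x')=G[(x,0),(x',0)]\qquad(x,x'\in\Z^n).
\]
For a symplectic integer matrix $A$, the automorphism $G$ of $\T^{2n}$ with $\chi_k\circ G=\chi_{Ak}$ has $DG^{\mathsf T}=A$. It is therefore monotone as soon as $Q\circ A\geq Q$. We use the following monotone semialgebraic maps of $\T^{2n}$, where $\one_i$ denotes the $i$-th unit vector.
\begin{enumerate}[(a)]
\item The automorphism $U$ with $A(x,\xi)=(x+\xi,\xi)$. It increases $Q$ by $\xi\cdot\xi$, so $U^0$ is the orthogonal projection onto the modes with $\xi=0$.
\item For $M\in\GL_n(\Z)$, the automorphism $L_M$ with $A(x,\xi)=(Mx,(M^{\mathsf T})^{-1}\xi)$. Here $\overline{L_M}(x,x')=\one_{x'=Mx}$.
\item The automorphism $Z_i$ with $A(x,\xi)=(x,\xi+x_i\one_i)$. Here $\overline{Z_i}(x,x')=\one_{x'=x}\one_{x_i=0}$.
\item The map $B_*$ which acts as the shear $B$ of Example \ref{ex:shear} on every pair $(\zeta_i,\omega_i)$. Here $\overline{B_*}(x,x')=a^{|x|}\one_{x'=x}$.
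\item The map $H_i$ which acts as $H$ on $(\zeta_i,\omega_i)$ and fixes the other coordinates. By Lemma \ref{lem:H}, $\overline{H_i}$ reverses the sign of $x_i$ with weight $2a^{2|x_i|}$, and leaves $x$ unchanged with weight $-a^{4|x_i|}$. For $x_i=0$ these weights add up to $1$.
\end{enumerate}
By Lemma \ref{lem:compose} and (a), for any monotone $G_1,\dots,G_r$ we have
\begin{equation}\label{eq:sandwich}
(U\circ G_1\circ U\circ\dots\circ U\circ G_r\circ U)^0=\overline{G_1}\cdots\overline{G_r},
\end{equation}
where the right-hand side is extended by zero to the modes with $\xi\neq0$.

\begin{defn}
A \emph{program} on $\Z^n$ is a finite list of instructions acting on a vector $x\in\Z^n$, whose coordinates are called \emph{registers}. There are three kinds of instruction:
\begin{enumerate}[(i)]
\item a \emph{linear step} replaces $x$ by $Mx$, for a given $M\in\GL_n(\Z)$;
\item a \emph{test} lets the run continue only if a given register is zero;
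\item a \emph{flip} either reverses the sign of a given register or leaves it unchanged.
\end{enumerate}
The program \emph{computes} the relation consisting of all pairs $(x,x')$ such that some complete run leads from $x$ to $x'$.
\end{defn}

\begin{prop}\label{prop:program}
Let $R$ be the relation computed by a program on $\Z^n$. There are a symplectic semialgebraic Anosov diffeomorphism $F$ of $\T^{2n+2}$, computable from the program, a trace-class matrix $T$ on $\ell^2(\Z^n)$ and a constant $C$ such that $d_F(z)=\det(\Id-zT)$ and
\[
e^{-C|x|}\leq T(x,x')\leq a^{|x|}\ \text{ if }(x,x')\in R,\qquad T(x,x')=0\ \text{ otherwise.}
\]
\end{prop}

\begin{proof}
We add one register $x_0$ and translate the program into a list $G_1,\dots,G_r$ of monotone maps of $\T^{2n+2}$. The list begins with $Z_0$. Linear steps and tests are translated by (b) and (c). The two weights in (e) have opposite signs, which could cause cancellations, so we use each of them twice. A flip of $x_i$ is translated into the five maps
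\[
\text{add $x_i$ to $x_0$},\qquad H_i,\qquad H_0,\qquad\text{subtract $x_i$ from $x_0$},\qquad Z_0,
\]
of which the first and fourth are of type (b). Suppose that $x_0=0$ before this block. If $x_i=0$, then the product of the five reduced matrices leaves $x$ unchanged, with weight $1$. If $x_i\neq0$, then the final test is passed exactly when $H_i$ and $H_0$ take the same branch. So the block reverses $x_i$ with weight $4a^{4|x_i|}$ and leaves it unchanged with weight $a^{8|x_i|}$. In all cases the weight is at least $a^{8|x_i|}$.

The matrix $T_1=\overline{G_1}\cdots\overline{G_r}$ is thus supported on vectors with $x_0=0$, where $T_1(x,x')$ is a sum of positive weights over the runs from $x$ to $x'$. The vectors met during a run from $x$ have norm $O(|x|)$. Hence $T_1$ has support $R$, and $T_1(x,x')\geq e^{-C_1|x|}$ on $R$ for some $C_1$. By \eqref{eq:sandwich} the entries of $T_1$ are entries of a unitary matrix, so they are at most $1$. Now let
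\[
F=U\circ B_*\circ U\circ G_1\circ U\circ\dots\circ U\circ G_r\circ U .
\]
By \eqref{eq:sandwich}, $F^0$ is the matrix $T(x,x')=a^{|x|}T_1(x,x')$, extended by zero. It satisfies the stated bounds. Each of its rows has a bounded number of non-zero entries, so its entries are summable.

By (a) and \eqref{eq:Bgain}, the transposed derivative of $U\circ B_*$ increases $Q$ by at least $\sum_i\big(\xi_i^2+\frac57(x_i+\xi_i)^2\big)$, which is positive definite. So $F$ is strictly monotone by Lemma \ref{lem:compose}, and Proposition \ref{prop:det} applies.
\end{proof}

\subsection{Linear automata}

A program \emph{implements} a relation $R$ on $\Z^n$ if it has the form of a program on $\Z^{n+n'}$ and computes $\{((x,0),(x',0)):(x,x')\in R\}$. The last $n'$ registers are called \emph{auxiliary}. The following lemma is proved in Appendix \ref{sec:aux}.

\begin{lem}\label{lem:compile}
For $1\leq j\leq q$ let $V_j\subseteq\Q^n$ be a subspace and let $M_j\in\GL_n(\Z)$ satisfy $M_j\equiv\Id\pmod 2$. Then
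\[
R=\bigcup_{j=1}^q\{(x,M_jx):x\in V_j\cap\Z^n\}
\]
is implemented by a program with $2n+q$ auxiliary registers, which can be computed from these data.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We record the current vertex in a pattern of signs. For $s,t\in S$ let $\epsilon_{s,t}=-1$ if $s=t$ and $\epsilon_{s,t}=1$ otherwise, and put
\[
\iota(s,y)=\big(y,(\epsilon_{s,t}\,y)_{t\in S}\big)\in\Q^{n(1+\#S)}\qquad(s\in S,\ y\in\Q^n).
\]
The map $\iota$ is injective on $X$, and $|\iota(s,y)|=(1+\#S)|y|$. For an edge $e$ from $s$ to $s'$, let $\widetilde V_e=\iota(s,V_e)$, and let $\widetilde M_e$ be block diagonal with blocks $M_e$ and $\epsilon_{s,t}\epsilon_{s',t}M_e$, $t\in S$. Then $\widetilde M_e\equiv\Id\pmod2$ and $\widetilde M_e\,\iota(s,y)=\iota(s',M_ey)$.

The relation $R$ defined by the data $(\widetilde V_e,\widetilde M_e)$ consists of $(0,0)$ and the pairs $(\iota(s,y),\iota(s',y'))$ with $(s,y)\to(s',y')$. We apply Lemma \ref{lem:compile} and then Proposition \ref{prop:program}. The resulting matrix is the direct sum of the entry $1$ at the origin, a matrix $T$ indexed by $\iota(X)$ and satisfying (i), and a zero matrix. This gives (ii). All steps are effective, and the number of registers depends only on $n$, $\#S$ and the number of edges.
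\end{proof}

\section{Resonances for maps associated to counter automata}\label{sec:counter}

\subsection{The complete spectrum}

\begin{defn}
A \emph{counter automaton} with $r$ counters is a finite directed graph with edge set $E$ and two distinct marked vertices $s_0$ and $s_1$. Each edge $e$ carries a vector $v_e\in\Z^r$ and a set of \emph{tested} counters. All counters start at zero. An edge $e$ may be traversed only if its tested counters are zero, and traversing it adds $v_e$ to the counters. We write $\mathcal L$ for the set of \emph{accepted paths}, that is, paths from $s_0$ to $s_1$ obeying these rules, and $|w|$ for the length of a path $w$.
\end{defn}

Counters may become negative, and there is no test for being non-zero. We set
\[
\eps=3+2\sqrt2,\qquad\Lambda=\eps^2=17+12\sqrt2 .
\]

\begin{prop}\label{prop:counter}
From a counter automaton one can compute a symplectic semialgebraic Anosov diffeomorphism $F$ of a torus such that
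\[
d_F(z)=(1-z)\prod_{w\in\mathcal L}\ \prod_{h\in\Z\setminus\{0\}}\big(1-W_{w,h}\,z^{2|w|+2}\big),
\]
where the numbers $W_{w,h}>0$ satisfy
\begin{equation}\label{eq:W}
c\,|h|\Lambda^{|w|}\leq-\log W_{w,h}\leq C\,|h|\Lambda^{|w|}
\end{equation}
for some $c,C>0$. The dimension depends only on the numbers of vertices, edges and counters.
\end{prop}

\begin{proof}
We construct a linear automaton whose cycles follow an accepted path forwards and then undo it. The idea of undoing a computation from its recorded history is due to Bennett \cite{Be}.

\emph{The automaton.} Let $\mathcal O=\Z[\sqrt2]$, identified with $\Z^2$. The lattice consists of the vectors
\[
y=(u,\kappa,\rho,\tau)\in\mathcal O\times\mathcal O^r\times\mathcal O^E\times\mathcal O^E .
\]
Here $u$ will serve as a unit of measurement, $\kappa$ holds the counters, $\rho$ records the path, and $\tau$ specifies which path is to be taken. For $e\in E$ define
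\[
M_e(u,\kappa,\rho,\tau)=\eps\cdot\big(u,\ \kappa+2uv_e,\ \eps\rho+2u\one_e,\ \tau\big).
\]
This map is $\mathcal O$-linear and triangular, with diagonal entries $\eps$ and $\eps^2$. As $\eps$ is a unit congruent to $1$ modulo $2$, the map $M_e$ is an automorphism of the lattice congruent to $\Id$ modulo $2$. The vertices are those of the counter automaton together with a new vertex $*$. The edges are:
\begin{itemize}
\item each $e\in E$, with matrix $M_e$ and with the guard that the tested coordinates of $\kappa$ vanish;
\item a \emph{turn} from $s_1$ to $*$, with matrix $\Id$ and guard $\rho=\tau$;
\item for each $e\in E$ a loop at $*$, with matrix $M_e^{-1}$ and no restriction;
\item a \emph{restart} from $*$ to $s_0$, with matrix $\Id$ and guard $u\in\Q$, $\kappa=0$, $\rho=0$.
\end{itemize}
For any word $w=e_1\dots e_\ell$ in the alphabet $E$, put $M_w=M_{e_\ell}\cdots M_{e_1}$, $v(w)=\sum_iv_{e_i}$ and $\varrho(w)=2\sum_i\eps^{\ell-i}\one_{e_i}$. By induction,
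\begin{equation}\label{eq:orbit}
M_w(h,0,0,\tau)=\eps^{|w|}\big(h,\ 2h\,v(w),\ h\,\varrho(w),\ \tau\big).
\end{equation}
Since $\eps>2$, a sum of distinct powers of $\eps$ determines the exponents involved. Hence $\varrho$ is injective on words.

\emph{Closed walks.} Consider a closed walk of configurations, and choose an edge for each step. If it never restarts, then it never turns, so it uses only matrices $M_e$ or only matrices $M_e^{-1}$. A product of $\ell\geq1$ such matrices is triangular with diagonal entries $\eps^{\pm\ell}$ and $\eps^{\pm2\ell}$, and fixes no non-zero vector. So the walk does restart.

Just after a restart the configuration is $(s_0,(h,0,0,\tau))$ with $h\in\Z$. The walk then follows a path $w$ from $s_0$ to $s_1$ and turns. By \eqref{eq:orbit}, the guard of the turn says that $\tau=h\varrho(w)$. Thus $h\neq0$, because configurations are non-zero, and $w$ is determined by the configuration. As $h\neq0$, \eqref{eq:orbit} also shows that the guards along $w$ are exactly the tests of the counter automaton, so $w\in\mathcal L$.

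After the turn the walk makes some loops at $*$ and restarts with a vector $(h',0,0,\tau')$, where $h'\in\Z$. So $M_{w'}(h',0,0,\tau')=M_w(h,0,0,\tau)$ for some word $w'$. The first coordinate gives $\eps^{|w'|}h'=\eps^{|w|}h$. No non-zero power of $\eps$ is rational, so $|w'|=|w|$ and $h'=h$. The third coordinate now gives $w'=w$, and the fourth gives $\tau'=\tau$. The walk has therefore returned to its starting point.

We conclude that the closed walks are exactly the repetitions of certain cycles $\gamma_{w,h}$, one for each $w\in\mathcal L$ and $h\in\Z\setminus\{0\}$. With $w_i$ denoting the prefix of $w$ of length $i$, the cycle $\gamma_{w,h}$ visits each of the distinct vectors
\[
y_i=h\eps^i\big(1,\ 2v(w_i),\ \varrho(w_i),\ \varrho(w)\big),\qquad0\leq i\leq|w|,
\]
once at a vertex of the counter automaton and once at $*$. It thus consists of $2|w|+2$ distinct configurations.

\emph{The determinant.} Let $F$ and $T$ be given by Theorem \ref{thm:A}, and let $W_{w,h}$ be the product of the entries of $T$ around $\gamma_{w,h}$. For $j\geq0$ the norm of $\eps^j\in\Z^2$ is comparable to the real number $\eps^j$, and both of its coordinates are non-negative. Hence $|y_i|$ is comparable to $|h|\eps^{i+|w|}$, uniformly in $w$, $h$ and $i$. So $\sum_i|y_i|$ is comparable to $|h|\Lambda^{|w|}$, and Theorem \ref{thm:A}(i) gives \eqref{eq:W}. Finally, $\Tr T^j$ is the sum of $(2|w|+2)\,W_{w,h}^{\,j/(2|w|+2)}$ over all $(w,h)$ for which $2|w|+2$ divides $j$. This gives the product formula for small $z$. By \eqref{eq:W} the product converges locally uniformly on $\C$.
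\end{proof}

\subsection{Undecidability}\label{sec:undecidable}

A \emph{register machine} has finitely many counters with values in $\N_0$ and two kinds of instruction: ``add $1$ to $\mathsf c$'', and ``if $\mathsf c=0$ go to one instruction, otherwise subtract $1$ from $\mathsf c$ and go to another''. Such machines compute all partial computable functions \cite{Mi}. We recall how a counter automaton imitates them.

A \emph{transfer} of a counter $\mathsf c$ to a counter $\mathsf c'$ takes place at a new vertex. This vertex has a loop which subtracts $1$ from $\mathsf c$ and adds $1$ to $\mathsf c'$, and it can be left only by an edge testing $\mathsf c$. A \emph{round trip} of $\mathsf c$ is a transfer to an empty auxiliary counter followed by a transfer back. If $\mathsf c<0$, there is no way through a round trip. If $\mathsf c\geq0$, there is exactly one; it has length $2\mathsf c+O(1)$ and leaves all counters unchanged.

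The conditional instruction is imitated by two alternatives: an edge testing $\mathsf c$, and an edge subtracting $1$ from $\mathsf c$ followed by a round trip of $\mathsf c$. Exactly one of them can be completed, namely the correct one. So for every $s$ there is exactly one admissible path completing $s$ instructions, provided the machine runs that long, and it follows the true computation.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix a register machine which halts on input $j$ exactly when the $j$-th Turing machine halts. Let $\mathcal C_j$ be the counter automaton whose first edge adds $j$ to the input counter and which then imitates this machine, with $s_1$ the halting state. Its graph and its number of counters do not depend on $j$. So Proposition \ref{prop:counter} produces maps $F_j$ on a torus of fixed dimension. If the machine does not halt, then $\mathcal L=\emptyset$ and $d_{F_j}(z)=1-z$. If it halts, then $\mathcal L\neq\emptyset$ and $d_{F_j}$ has infinitely many zeros.

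In the first case the function $\sum_iz^{-i-1}\int(f\circ F_j^i)g\,dm$, for smooth $f$ and $g$, has at most a simple pole at $1$ and no other pole in $\C\setminus\{0\}$. The correlations therefore converge faster than any exponential, and their limit is $\int f\,dm\int g\,dm$ because volume-preserving Anosov diffeomorphisms of tori are mixing. In the second case, a non-trivial resonance is a pole of this function for some $f$ and $g$, which rules out super-exponential mixing.
\end{proof}

\section{Anosov maps with prescribed decay rates for resonances}\label{sec:rates}

\subsection{Counting resonances}

For a counter automaton we set
\[
\Sigma(n)=\sum_{w\in\mathcal L,\ |w|\leq n}\Lambda^{-|w|}.
\]

\begin{lem}\label{lem:count}
If $\mathcal L\neq\emptyset$, then the map $F$ of Proposition \ref{prop:counter} satisfies
\[
\dl(F)=1+\liminf_{n\to\infty}\frac{\log_\Lambda\Sigma(n)}n,\qquad
\du(F)=1+\limsup_{n\to\infty}\frac{\log_\Lambda\Sigma(n)}n .
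\]
\end{lem}

\begin{proof}
Put $S(t)=t\,\Sigma(\log_\Lambda t)$. Each pair $(w,h)$ contributes $2|w|+2$ resonances of modulus $W_{w,h}^{1/(2|w|+2)}$. By \eqref{eq:W}, they have modulus at least $e^{-t}$ whenever $|h|\Lambda^{|w|}\leq t/C$. Counting the possible $h$ for each $w$ gives $N_F(e^{-t})\geq S(t/C)$.

Conversely, if they have modulus at least $e^{-t}$, then $c|h|\Lambda^{|w|}\leq(2|w|+2)t$. Since $\log\Lambda>3$, for large $t$ this forces $2|w|+2\leq\log t$, and hence $|h|\Lambda^{|w|}\leq c^{-1}t\log t$. Therefore
\[
S(t/C)\leq N_F(e^{-t})\leq1+2(\log t)\,S(c^{-1}t\log t)
\]
for large $t$. The lemma follows on taking logarithms.
\end{proof}

\begin{example}
Take no counters, $\nu$ loops at $s_0$, and one edge from $s_0$ to $s_1$. There are $\nu^{\ell-1}$ accepted paths of length $\ell$, so $\dl(F)=\du(F)=\max(1,\log_\Lambda\nu)$. For $\nu=100$ this gives the non-integer exponent $1.306\ldots$.
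\end{example}

\subsection{Realising the exponents}

\begin{proof}[Proof of Theorem \ref{thm:C}, (ii)$\Rightarrow$(i)]
Let $(\delta_j)$ be a computable sequence of rationals with limit inferior $\alpha$ and limit superior $\beta$. After truncation we may assume that $1\leq\delta_j\leq\lceil\beta\rceil$. Put $\nu=35^{\lceil\beta\rceil}$ and $\mu=\log_\Lambda\nu>\lceil\beta\rceil$. As $\mu$ is computable, there is a computable sequence of rationals $\gamma_j\in[0,1]$ with $\mu\gamma_j-\delta_j\to0$.

\emph{Slowing down the sequence.} Let $i_j=((j+1)!)^2-1$. For $i_{j-1}<i\leq i_j$ and $j\geq1$ put $\tilde\gamma_i=\gamma_j$, and define
\[
p(i)=\lfloor\tilde\gamma_1+\dots+\tilde\gamma_i\rfloor,\qquad q(i)=i-p(i).
\]
When $i$ increases by one, exactly one of $p(i)$ and $q(i)$ increases by one. Since $i_{j-1}\leq i_j/(j+1)^2$, we have
\begin{equation}\label{eq:hold}
\mu\,p(i)/i=\delta_j+o(1)\quad\text{uniformly for }\ i_j/(j+1)\leq i\leq i_j,
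\end{equation}
as $j\to\infty$. For all $i_{j-1}<i\leq i_j$, the same quantity is within $o(1)$ of a convex combination of $\delta_{j-1}$ and $\delta_j$.

There is a register machine which never halts and has two output counters $\mathsf p$ and $\mathsf q$ that are only ever increased, and which run through the pairs $(p(i),q(i))$, $i=0,1,2,\dots$. Using a universal machine, we may take its instructions to be independent of $(\gamma_j)$, the index of this sequence being supplied as input. Let $i(s)$ be the value of $\mathsf p+\mathsf q$ after $s$ instructions. Then $i(s)\to\infty$ and $0\leq i(s+1)-i(s)\leq1$.

\emph{The automaton.} The first edge loads the input. The automaton then imitates the machine as in Section \ref{sec:undecidable}. Before each instruction it adds $1$ to a new counter $\mathsf s$, and adds $\mathsf s$ to a new counter $\mathsf k$. The latter is done by a round trip of $\mathsf s$ whose first loop also increases $\mathsf k$. After any completed instruction the automaton may pass to a second phase. For each $s\geq1$ there is exactly one path that does so after $s$ instructions. Its length is increasing in $s$, and is $O(s^2)$ because the counters subject to round trips are $O(s)$. At its end $\mathsf k$ equals $K_s=s(s+1)/2$.

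The second phase consists of rounds. A round subtracts $1$ from $\mathsf k$, performs a round trip of $\mathsf p$ in which both loops are replaced by $\nu$ parallel copies, and performs an ordinary round trip of $\mathsf q$. Between rounds the automaton may move to $s_1$ by an edge testing $\mathsf k$. An accepted path therefore makes exactly $K_s$ rounds. Each round has length $2i(s)+O(1)$ and can be made in $\nu^{2p(i(s))}$ ways.

So for each $s\geq1$ there are $\nu^{2K_sp(i(s))}$ accepted paths, all of the same length
\begin{equation}\label{eq:ls}
\ell_s=2K_s\big(i(s)+O(1)\big),
\end{equation}
and there are no others. The sequence $\ell_s$ is strictly increasing, and $\ell_{s+1}/\ell_s\to1$. The size of the automaton depends only on $\nu$, and so the dimension of the associated map $F$ depends only on $\lceil\beta\rceil$.

\emph{The exponents.} Write $\eta_s=\mu\,p(i(s))/i(s)$ for large $s$, so that $\alpha-o(1)\leq\eta_s\leq\beta+o(1)$. By \eqref{eq:ls},
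\begin{equation}\label{eq:Sigma}
\Sigma(n)=\sum_{s:\ \ell_s\leq n}\Lambda^{(\eta_s-1+o(1))\ell_s},
\end{equation}
where the $o(1)$ refers to $s\to\infty$. The sum has at most $n$ terms, and its last term has $\ell_s=(1-o(1))n$. Since $\beta\geq1$, it follows that
\[
\alpha-1-o(1)\leq n^{-1}\log_\Lambda\Sigma(n)\leq\beta-1+o(1).
\]
Now let $s_j$ be the first time at which $i(s_j)=i_j$, and take $n=\ell_{s_j}$. The terms of \eqref{eq:Sigma} with $i(s)<i_j/(j+1)$ have $\ell_s=o(n)$ by \eqref{eq:ls}, so they contribute $\Lambda^{o(n)}$. The other terms have $\eta_s=\delta_j+o(1)$ by \eqref{eq:hold}, and they include the term with $\ell_s=n$. As $\delta_j\geq1$, we obtain
\[
n^{-1}\log_\Lambda\Sigma(n)=\delta_j-1+o(1)\qquad(n=\ell_{s_j}).
\]
Hence $n^{-1}\log_\Lambda\Sigma(n)$ has limit inferior $\alpha-1$ and limit superior $\beta-1$, and Lemma \ref{lem:count} completes the proof.
\end{proof}

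\subsection{The computability constraint}

\begin{proof}[Proof of Theorem \ref{thm:C}, (i)$\Rightarrow$(ii)]
Let $F$ be a semialgebraic Anosov diffeomorphism of $\T^d$, with resonances $\lambda_n$, and let $M(t)=\max_{|z|=e^t}|d_F(z)|$. By \eqref{eq:jez} the function $d_F$ has order zero, so $d_F(z)=\prod_n(1-\lambda_nz)$. Recall that $|\lambda_n|\leq1$. Jensen's formula gives the first of the inequalities
\[
t\,N_F(e^{-t})\leq\log M(2t),\qquad\log M(t)\leq(t+1)\,N_F(e^{-2t})+O(1).
\]
The second follows from the product formula, since $\sum_{|\lambda_n|<e^{-2t}}|\lambda_n|e^t=O(1)$ by \eqref{eq:jez}. As $N_F\geq1$, the quotient $\log\log M(t)/\log t$ has limit inferior $1+\dl(F)$ and limit superior $1+\du(F)$.

Write $d_F(z)=\sum_jc_jz^j$ and $\Xi(t)=\sum_j|c_j|e^{jt}$. Cauchy's estimate gives $|c_j|e^{jt}\leq e^{-j}M(t+1)$, so $M(t)\leq\Xi(t)\leq2M(t+1)$. By monotonicity, the sequence
\begin{equation}\label{eq:seq}
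\frac{\log\log\Xi(t)}{\log t}-1,\qquad t=2,3,\dots,
\end{equation}
has limit inferior $\dl(F)$ and limit superior $\du(F)$.

It remains to approximate its terms by an algorithm. The finite set of fixed points of $F^j$, and the values of $DF^j$ on it, are defined by first-order formulas over the ordered field $\R$ with rational coefficients, which can be computed from $j$. By Tarski's decision procedure \cite{Ta}, the inner sums in \eqref{eq:det} can be computed to any precision, and so can the $c_j$. Fix an integer $C$ for which \eqref{eq:jez} holds. Cauchy's estimate then gives an explicit bound for the tail of the series $\Xi(t)$. So an algorithm can print, for each $t$, a rational number within $1/t$ of \eqref{eq:seq}. This is the required sequence.
\end{proof}

\appendix

\section{Auxiliary results}\label{sec:aux}

Adding to one register an integer linear combination of the others is a linear step. Every program has a \emph{reverse}, obtained by reading it backwards and inverting its linear steps, and the reverse computes the inverse relation.

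\begin{lem}\label{lem:guard}
Let $Y$ be a union of $q$ subspaces of $\Q^n$. Then the relation $\{(x,x):x\in Y\cap\Z^n\}$ is implemented by a program with $q$ auxiliary registers.
\end{lem}

\begin{proof}
Write each subspace as the common kernel of finitely many integer linear forms, allowing the zero form. A point $x$ lies in $Y$ if and only if $f_1(x)\cdots f_q(x)=0$ for every choice of one form $f_j$ from each subspace. It therefore suffices to check one such condition, and then to concatenate the resulting programs.

Let $y_1,\dots,y_q$ be auxiliary registers, tested to be zero at the start. Add $f_1(x)$ to $y_1$. Then, for $j=2,\dots,q$ in turn,
\[
\text{add }y_{j-1}-2^{j-2}f_j(x)\text{ to }y_j,\qquad\text{flip }y_j,\qquad\text{add }y_{j-1}+2^{j-2}f_j(x)\text{ to }y_j .
\]
After this step $y_j$ equals $2y_{j-1}$ or $2^{j-1}f_j(x)$, and both are possible. So the possible values of $y_q$ are exactly $2^{q-1}f_j(x)$ for $1\leq j\leq q$. Now test $y_q$, and run the reverse of all the instructions preceding this test, which ends by testing that every $y_j$ is zero. No instruction changes $x$, and a complete run exists precisely when some $f_j(x)$ vanishes.
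\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compile}]
We use two auxiliary blocks $x',u\in\Z^n$, tested to be zero at the start, and the $q$ auxiliary registers of Lemma \ref{lem:guard}. Let $\Pi$ be the following program. First add $x$ to $x'$. Then, for $j=1,\dots,q$ in turn:
\begin{enumerate}[(1)]
\item add $x$ to $u$, and flip each register of $u$;
\item add $\frac12(M_j-\Id)(x+u)$ to $x'$;
\item flip each register of $u$, subtract $x$ from $u$, and test that $u=0$.
\end{enumerate}
Step (2) is a linear step because $M_j\equiv\Id\pmod2$. The program $\Pi$ never changes $x$. For each $j$ it has a run from $(x,0)$ to $(x,M_jx)$, obtained by choosing $u=x$ in round $j$ and $u=-x$ in all other rounds. It may have other runs as well.

Let $\Pi'$ be the same program with the roles of $x$ and $x'$ exchanged and with $M_j^{-1}$ in place of $M_j$. Its reverse never changes $x'$, and has a run from $(x,M_jx)$ to $(0,M_jx)$ for each $j$.

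The relation $R$ is the set of integer points of a union of $q$ subspaces of $\Q^{2n}$. The required program is as follows. Run $\Pi$; check that $(x,x')\in R$, using Lemma \ref{lem:guard}; run the reverse of $\Pi'$; test that $x=0$; and exchange the blocks $x$ and $x'$. The check ensures that every complete run realises a pair in $R$. The runs exhibited above show that every pair in $R$ is realised. All auxiliary registers are zero at the end.
\end{proof}

\end{document}
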